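\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\risk}{\mathfrak R_n}
\newcommand{\wh}{\widehat}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\argmin}{argmin}

\title{On Estimation of Polytopal Supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $n$ points are drawn uniformly from an unknown convex polytope in $\R^d$ with at most $r$ vertices. The minimax risk under the symmetric difference loss is known to be $O(r\log n/n)$, and Brunel conjectured that the logarithm can be removed. We disprove the conjecture and determine the minimax rate for all $r$ and $n$, up to constants that depend only on $d$. For every fixed $r\ge d+2$ the rate is $\log\log n/n$. When $r$ grows, the logarithm remains iterated in dimensions two and three, whereas a full logarithm can be necessary from dimension four on. The same rate holds for polytopes with at most $r$ facets. It is attained by an enclosing polytope of minimum volume, and by a penalized version that does not use $r$. Our lower bound also shows that the VC dimension of $r$-vertex polytopes has order $r\log r$ in every fixed dimension $d\ge4$.
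\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent and uniformly distributed on an unknown convex body $P\subset\R^d$, where $d\ge2$ and $n\ge d+1$. We study the estimation of $P$ when it is a polytope. For $r\ge d+1$, the parameter spaces are
\begin{align*}
\cV_r&=\{\text{$d$-dimensional convex polytopes with at most $r$ vertices}\},\\
\cF_r&=\{\text{$d$-dimensional convex polytopes with at most $r$ facets}\}.
\end{align*}
With $|\cdot|$ denoting volume, the minimax risk of a class $\cC$ is
\[
\risk(\cC)=\inf_{\wh P}\sup_{P\in\cC}\E\frac{|\wh P\sd P|}{|P|}.
\]
For the class of all convex bodies this risk has order $n^{-2/(d+1)}$, and the convex hull of the sample attains it \citep{B16}. For a polytope, the convex hull has far more vertices than its target, and one expects to gain by limiting their number.

The size of this gain has remained unknown. \citet{B16} proved that
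\[
\frac cn\le\risk(\cV_r)\le\frac{Cr\log n}{n},
\]
and gave a lower bound linear in $r$ in the plane. In Section 3.2 of that paper he conjectured that $\risk(\cV_r)\le Cr/n$. The survey \citet[Section 2.2]{B18} records the question as open, and we know of no later improvement of either bound.

We show that the conjecture is false and find the exact rate. Put $N=n^{(d-1)/(d+1)}$ and
\begin{equation}\label{eq:psi}
\psi(r)=\begin{cases}
1,& r=d+1,\\
r\log\log(16N/r),& d+2\le r\le N,\ d\le3,\\
r\log\log(16N/r)+r\log\min\{r,N/r\},& d+2\le r\le N,\ d\ge4,\\
N,&\text{otherwise}.
\end{cases}
\end{equation}
Our main result is that, for all $r$ and $n$,
\[
\risk(\cV_r)\asymp\risk(\cF_r)\asymp\psi(r)/n .
\]
Thus one vertex beyond a simplex already costs a factor $\log\log n$. There is also a transition between dimensions three and four. If $r\asymp N^{a}$ with $0<a<1$, the rate is $r\log\log n/n$ for $d\le3$ and $r\log n/n$ for $d\ge4$.

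The starting point is an idea of \citet{GHZ}, who found the rate $k\log\log(16n/k)$ for monotone signals with $k$ constant pieces; see \citet{SHH} for an extension to univariate splines. In their argument the shape constraint ties each fitted piece to a true change point. The error is then controlled by about $k\log(n/k)$ dyadic blocks, of which the fit can use only about $k$, and the cost of selecting them is an iterated logarithm. Here convexity ties each cap that the estimator cuts off to the faces of $P$, and Macbeath regions take the place of the dyadic blocks. This gives the upper bound for $\cF_r$, and for $\cV_r$ when $d\le3$. In higher dimensions a polytope with $r$ vertices may have order $r^{\lfloor d/2\rfloor}$ facets, so both bounds need further arguments. The upper bound uses an entropy estimate for $\cV_r$, and the lower bound uses convex hulls of well-distributed points on a torus.

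Section \ref{sec:rates} states the upper and lower bounds, and Section \ref{sec:adapt} treats unknown $r$. Section \ref{sec:disc} discusses computation and related problems. The proofs are in Section \ref{sec:proofs} and the appendix.

\paragraph{Notation}
The positive constants $c,C,C_0,\dots$, and those implied by $\lesssim$ and $\asymp$, depend only on $d$. The values of $c$ and $C$ may change between occurrences. We write $a\vee b=\max\{a,b\}$, $\#A$ for cardinality, $\B$ for the closed Euclidean unit ball, and $h_K$ for the support function of $K$. The symbol $\cC_r$ stands for either $\cV_r$ or $\cF_r$, and $\cC_\infty$ is the class of all convex bodies, with $\psi(\infty)=N$. Let $\wh K=\conv\{X_1,\dots,X_n\}$. A \emph{cap} of a convex body is an intersection with a closed halfspace that has positive volume. A \emph{flag} of a polytope is a chain of faces of dimensions $0,1,\dots,d-1$. Probabilities are outer probabilities where necessary.

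\section{Minimax rates}\label{sec:rates}

We begin with the upper bound. The maximum likelihood estimator over $\cC_r$ is
\begin{equation}\label{eq:mle}
\wh P_r\in\argmin\big\{|Q|:Q\in\cC_r,\ Q\supset\wh K\big\}.
\end{equation}
A minimizer exists almost surely by compactness, and any choice is allowed. Note that $\wh P_\infty=\wh K$.

\begin{thm}\label{thm:upper}
For every $d+1\le r\le\infty$, $P\in\cC_r$ and $t\ge0$,
\[
\P\Big\{\frac{|\wh P_r\sd P|}{|P|}>C\,\frac{\psi(r)+t}{n}\Big\}\le e^{-t}.
\]
In particular, $\risk(\cC_r)\le C\psi(r)/n$.
\end{thm}

The case $r=\infty$ is due to \citet{B17}. For finite $r$ the constraint in \eqref{eq:mle} matters, because the risk of $\wh K$ at any fixed polytope has order $(\log n)^{d-1}/n$ \citep{BB}.

We next explain why an iterated logarithm is needed as soon as $r=d+2$. As in the two-piece construction of \citet{GHZ}, we place perturbations of equal size and different dyadic shapes at one point. Let $K=\{(x,y):x,y\ge0,\ x+y\le1\}$, let $q=21+\lfloor\frac12\log_2n\rfloor$, and let $0<\kappa\le1$. For $1\le j\le q$, remove from $K$ the corner
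\begin{equation}\label{eq:corner}
T_j=\conv\{(0,0),\ (\kappa2^{-j},0),\ (0,2^{j-q-1})\}
\end{equation}
to obtain a quadrilateral $P_j$. Each corner has area $\epsilon|K|$, where $\epsilon=\kappa2^{-q-1}$. If $i<j$, the part of $T_i$ with $x>\kappa2^{-i-1}$ misses $T_j$ and has a quarter of this area. Hence $|P_i\sd P_j|\ge\epsilon|K|/4$. Choose $\kappa$ so that
\[
\epsilon=\min\Big\{2^{-q-1},\frac{\log q}{4n}\Big\}\asymp\frac{\log\log(16n)}n .
\]
Fano's inequality, in the form of Proposition \ref{prop:fano}, bounds the risk below by $\epsilon/32$. For $d>2$, take pyramids over $K$ and all $P_j$ with a common apex, $d-2$ times. Each step adds one vertex and one facet and preserves ratios of volumes. This proves
\begin{equation}\label{eq:d+2}
\risk(\cC_{d+2})\ge c\,\frac{\log\log(16n)}{n}.
\end{equation}

For larger $r$ we place many copies of a local construction on a polyhedral paraboloid. Copies of \eqref{eq:corner} give the iterated logarithm in \eqref{eq:psi}. Two four-dimensional constructions, one for facets and one for vertices, give the additional term for $d\ge4$.

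\begin{thm}\label{thm:lower}
For every $d+1\le r\le\infty$, we have $\risk(\cC_r)\ge c\,\psi(r)/n$.
\end{thm}

Together the two theorems give $\risk(\cC_r)\asymp\psi(r)/n$. \citet{B16} also considers polytopes contained in $[0,1]^d$ under the unnormalized loss $|\wh P\sd P|$. The rate is the same there. The upper bound follows from $|P|\le1$, and each family in our lower bounds can be mapped affinely into the cube so that its members have volume at least $c$.

\section{Adaptive estimation}\label{sec:adapt}

When $r$ is unknown, we select it by penalized likelihood, with a penalty proportional to the minimax rate. Let $\mathcal I=\{d+1\}\cup\{r\in\mathbb N:d+2\le r\le N\}\cup\{\infty\}$, and define
\begin{equation}\label{eq:pen}
\wh r\in\argmin_{r\in\mathcal I}\big\{n\log|\wh P_r|+\tau\psi(r)\big\},\qquad \wh P=\wh P_{\wh r}.
\end{equation}

\begin{thm}\label{thm:adapt}
There is a constant $\tau$, depending only on $d$, such that
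\[
\sup_{P\in\cC_r}\E\frac{|\wh P\sd P|}{|P|}\le C\,\frac{\psi(r)}n\qquad\text{for all }d+1\le r\le\infty .
\]
\end{thm}

One estimator is therefore rate optimal for simplices, for every class $\cC_r$, and for general convex bodies. The adaptive procedure of \citet{B16} has the bound $r\log n/n$ on $\cV_r$.

\section{Discussion}\label{sec:disc}

\subsection{Computational issues}

In the plane, \eqref{eq:mle} asks for an $r$-gon of least area around a convex polygon. This can be solved in polynomial time \citep{ACY}, and hence so can \eqref{eq:pen}. We do not provide an efficient algorithm for $d\ge3$ and growing $r$. We also make no attempt to optimize the dependence of the constants on $d$.

\subsection{Comparison with regression models}

For $d\le3$, the function $\psi$ has the same form as the rate of \citet{GHZ}. The length of the signal is replaced by $N$, the order of the number of disjoint caps of relative volume $1/n$ in a ball. The analogy depends on Euler's formula, which limits the number of flags to $O(r)$. In dimension four a polytope with $r$ facets can have order $r^2$ corners. An error then has many possible locations as well as many possible shapes, and this accounts for the extra term in \eqref{eq:psi}.

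The sampling model also matters. If one observes the indicator of $P$ with additive Gaussian noise at random design points, the minimax rate for fixed $r$ is $\log n/n$ \citep{B13}. In our model only the caps removed from $P$ need to be controlled, since $|\wh P_r|\le|P|$.

\subsection{Implications for the VC dimension}

\citet{Kup} proved that the VC dimension of $\cV_r$ is at most $8d^2r\log_2r$, and at least $dr/3$ for $r\ge2d$. He asked for this gap to be closed. For $\cF_r$, the factor $\log r$ is known to be necessary when $d\ge4$ \citep{CMK}. Our construction determines the dependence on $r$ for $\cV_r$, though not the dependence on $d$.

\begin{proposition}\label{prop:vc}
For every fixed $d\ge4$, the VC dimension of $\cV_r$ has order $r\log r$.
\end{proposition}

\section{Proofs}\label{sec:proofs}

\subsection{A critical lemma}

Let $K$ be a convex body. For $x$ in its interior, put
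\[
S(x)=(K-x)\cap(x-K),\qquad u(x)=|S(x)|,\qquad\text{and let}\quad m_K=\int_K\frac{dx}{u(x)\vee n^{-1}} .
\]
The set $x+S(x)$ is the Macbeath region at $x$. Thompson's metric on the interior of $K$ is
\[
\rho(x,y)=\sup_\ell\big|\log\ell(x)-\log\ell(y)\big|,
\]
where $\ell$ ranges over the nonzero affine functions that are nonnegative on $K$. Let $B(x,a)$ denote its open balls. We have $y\in x+\lambda S(x)$ if and only if $|\ell(y)-\ell(x)|\le\lambda\ell(x)$ for all such $\ell$. It follows that, for $0<a\le1$,
\begin{equation}\label{eq:balls}
x+\tfrac a2S(x)\subset B(x,a)\subset x+2aS(x),\qquad S(y)\subset e^{\rho(x,y)}S(x).
\end{equation}
In particular, $|B(x,a)|\asymp a^du(x)$, and $u\asymp u(x)$ on $B(x,a)$.

The next lemma supplies the analogue of the dyadic blocks. It is a version, for all scales at once, of the economic cap covering of \citet{ELR} and \citet{BL}. For Macbeath regions as metric balls, see \citet{VW} and \citet{AM}.

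\begin{lemma}\label{lem:key}
There are pairwise disjoint open sets $B_g\subset K$ and sets $M_g\subset\R^d$, indexed by a countable set $G$, with the following properties.
\begin{enumerate}
\item Every cap $A$ of $K$ satisfies $B_g\subset A\subset M_g$ for some $g\in G$.
\item $|M_g|\le C|B_g|$ for every $g\in G$.
\item $\#\{g\in G:|B_g|\ge1/n\}\le Cm_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=1/(3d)$, and let $G$ be a maximal $a$-separated set for $\rho$. Put $B_g=B(g,a/2)$ and $M_g=g+3dS(g)$. The sets $B_g$ are disjoint, and the second property follows from \eqref{eq:balls}. If $|B_g|\ge1/n$, then $u\vee n^{-1}\le C|B_g|$ on $B_g$. Such a set contributes at least $c$ to $m_K$, which proves the third property.

Let $A$ be a cap with centroid $x$. Minkowski's centroid inequality states that $x-A\subset d(A-x)$. Hence $(A-x)/d\subset S(x)$. Write $A=K\cap\{\ell\le w\}$, where $\min_K\ell=0$, and let $x_0\in A$ satisfy $\ell(x_0)=0$. Since $x+(x-x_0)/d\in A$, we have $(1+1/d)\ell(x)\le w$. Therefore
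\[
x+d^{-1}S(x)\subset A\subset x+dS(x).
\]
Choose $g\in G$ with $\rho(g,x)<a$. By \eqref{eq:balls},
\[
B_g\subset B(x,3a/2)\subset x+d^{-1}S(x),\qquad x+dS(x)\subset g+(2a+de^a)S(g)\subset M_g.\qedhere
\]
\end{proof}

\subsection{Proofs of upper bounds}

We use two geometric estimates, both proved in the appendix.

\begin{lemma}\label{lem:count}
If $P$ is a polytope of volume one with at most $T$ flags, then
\[
m_P\le C\min\big\{N,\ T\log^d(e+N/T)\big\}.
\]
\end{lemma}

\begin{lemma}\label{lem:entropy}
Let $k\ge1$ and $0<\epsilon\le1$. The convex hulls of at most $k$ points of $\B$ have an $\epsilon$-net for the Hausdorff distance whose cardinality has logarithm at most $Ck\log(1+\epsilon^{-(d-1)/2}/k)$.
\end{lemma}

By affine invariance and John's theorem, we assume throughout this subsection that $|P|=1$ and $c\B\subset P\subset C\B$. We write $\xi\preceq a$ if $\P\{\xi>C(a+t)\}\le e^{-t}$ for all $t\ge0$. When $a\ge1$, it suffices to prove the bound $Ce^{-ct}$ for $t\ge1$. If in addition $\xi\le Cn$, we may discard an event of probability $Ce^{-cn}$.

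Call a set \emph{vacant} if it contains no sample point. A fixed set $A\subset P$ is vacant with probability at most $e^{-n|A|}$. For a finite family $\mathcal A$ of subsets of $P$, the union bound thus gives
\begin{equation}\label{eq:union}
n\max\{|A|:A\in\mathcal A\text{ is vacant}\}\preceq\log\#\mathcal A .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For $r\ge d+2$, define
\[
\Delta_r=\sup\big\{|P\setminus Q|:Q\in\cC_r,\ Q\supset\wh K,\ |Q|\le2\big\}.
\]
Define $\Delta_{d+1}$ in the same way with the constraint $|Q|\le1$. Since $|\wh P_r|\le1$, we have $|\wh P_r\sd P|\le2|P\setminus\wh P_r|\le2\Delta_r$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
n\Delta_r\preceq\psi(r)\qquad\text{for }P\in\cC_r .
\end{equation}
For $d\ge4$ and $d+2\le r\le N$, considering $r\le\sqrt N$ and $r>\sqrt N$ separately shows that
\begin{equation}\label{eq:min}
r\min\{\log(r\log n),\ \log(eN/r)\}\lesssim\psi(r).
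\end{equation}

\textbf{Step 1: facets, and vertices for $d\le3$.}
Apply Lemma \ref{lem:key} to $P$. If the caps $A_1,\dots,A_k$ have vacant interiors, there is a set $J\subset G$ with $\#J\le k$ such that $B_g$ is vacant for every $g\in J$ and
\[
|A_1\cup\dots\cup A_k|\le\sum_{g\in J}|M_g|\le C\Big|\bigcup_{g\in J}B_g\Big|.
\]
The sets $B_g$ of volume below $1/n$ contribute at most $Ck/n$. The others are chosen from a fixed list of $m\le Cm_P$ sets, in at most $(e+em/k)^k$ ways. By \eqref{eq:union},
\begin{equation}\label{eq:caps}
n\sup|A_1\cup\dots\cup A_k|\preceq k\log(e+m_P/k),
\end{equation}
where the supremum is over caps with vacant interiors.

Let $d+2\le r\le N$. If $Q\in\cF_k$ contains $\wh K$, then $P\setminus Q$ is covered by $k$ such caps. For $d\le3$, Euler's formula shows that $\cC_r\subset\cF_{2r}$ and that $P$ has at most $12r$ flags. Lemma \ref{lem:count} gives $m_P\lesssim r\log^d(eN/r)$, so \eqref{eq:caps} yields \eqref{eq:goal}. In any dimension a flag is determined by a list of $d$ vertices, and also by a list of $d$ facets. Hence $P$ has at most $r^d$ flags, and
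\begin{equation}\label{eq:mP}
m_P\lesssim\min\{N,(r\log n)^d\}.
\end{equation}
With \eqref{eq:min} and \eqref{eq:caps}, this proves \eqref{eq:goal} for $\cF_r$ when $d\ge4$.

\textbf{Step 2: large $r$, and a first bound for vertices.}
Fix a constant $R$ with $P\subset R\B$. Let $\Xi_k$ be the supremum of $|P\setminus Q|$ over $Q\in\cV_k$ with $\wh K\subset Q\subset R\B$. For such a $Q$, take $Q'$ within distance $R\epsilon$ in the net of Lemma \ref{lem:entropy}, scaled by $R$. Then $Q\subset Q'+R\epsilon\B\subset Q+2R\epsilon\B$. The set $P\setminus(Q'+R\epsilon\B)$ is thus vacant, and its volume is at least $|P\setminus Q|-C\epsilon$. By \eqref{eq:union},
\begin{equation}\label{eq:Xi}
n\Xi_k\preceq n\epsilon+k\log\big(1+\epsilon^{-(d-1)/2}/k\big).
\end{equation}
Taking $k=n$ and $\epsilon=N/n$ gives $n|P\setminus\wh K|\preceq N$ for every convex body $P$. This proves \eqref{eq:goal} in the last case of \eqref{eq:psi}. It also shows that, for each constant $\epsilon_0>0$,
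\begin{equation}\label{eq:crude}
\P\{|P\setminus\wh K|>\epsilon_0\}\le Ce^{-cn}.
\end{equation}

If $|P\setminus\wh K|\le1/2$, then $\wh K$ contains a ball of radius $c$. Every convex $Q\supset\wh K$ with $|Q|\le2$ then lies in $R\B$, provided that $R$ is large enough. For $r\le N$, take $k=r$ and $\epsilon=r/n$ in \eqref{eq:Xi}. Since $\epsilon^{-(d-1)/2}/r=(N/r)^{(d+1)/2}$, we obtain for $\cV_r$ that
\begin{equation}\label{eq:v1}
n\Delta_r\preceq r\log(eN/r).
\end{equation}

\textbf{Step 3: a second bound for vertices.}
Let $P\in\cV_r$ and fix $t\ge1$. Put $\epsilon=C(\log n+t)/n$ and $W=\{u\le\epsilon\}$. By \eqref{eq:caps} with $k=1$, with probability at least $1-e^{-t}$ every vacant cap has volume at most $\epsilon/2$. An interior point $x$ of $P$ outside $\wh K$ lies on the bounding hyperplane of a vacant cap, and this cap contains half of $x+S(x)$. On the above event, therefore, $P\setminus\wh K\subset W$ up to a null set. By \eqref{eq:mP},
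\[
w:=n|W|\le n\epsilon\,m_P\lesssim(\log n+t)(r\log n)^d .
\]
If $w\le8t$, then $n\Delta_r\le8t$ on this event. Suppose that $w>8t$. By Chernoff's bound, the number $\nu$ of sample points in $W$ lies in $[w/2,2w]$ with probability at least $1-2e^{-t}$. Given $\nu$, these points are independent and uniform on $W$.

We use two known facts. First, $\cV_r$ picks out at most $\Pi(\nu)=(C\nu r^d)^{dr}$ subsets of any $\nu$ points. This is shown in the proof of Theorem 2 of \citet{Kup}, by counting sign patterns of determinants. Second, for a class with growth function at most $\Pi$ and for $\eta\nu\ge8$, the probability that $\nu$ independent points miss some member of measure greater than $\eta$ is at most $2\Pi(2\nu)2^{-\eta\nu/2}$ \citep{BEHW}. Apply this to the sets $W\setminus Q$, $Q\in\cV_r$, with $\eta\nu=C\{\log\Pi(2\nu)+t\}$. With probability at least $1-4e^{-t}$,
\[
n\Delta_r\le\eta w\le2\eta\nu\lesssim r\log(rw)+t\lesssim r\log(r\log n)+t.
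\]
The last step uses $r\log t\le r\log r+t$. Together with \eqref{eq:v1} and \eqref{eq:min}, this proves \eqref{eq:goal} for $\cV_r$ when $d\ge4$ and $d+2\le r\le N$.

\textbf{Step 4: simplices.}
We may take $P$ to be one fixed simplex. There is a constant $\epsilon_0$ such that the vertices of any simplex $Q$ with $|P\sd Q|\le\epsilon_0$ lie within $C|P\sd Q|$ of those of $P$, in a suitable order. Indeed, convergence of convex bodies in symmetric difference implies Hausdorff convergence \citep{SW}, so the vertices of $Q$ are close to those of $P$ when $\epsilon_0$ is small. Over a fixed ball at the center of each facet of $P$, the boundary of $Q$ is then the graph of an affine function with $L_1$ norm at most $|P\sd Q|$. All norms on affine functions are equivalent. Hence the facet hyperplanes, and with them the vertices, move by $O(|P\sd Q|)$.

For $\epsilon=2^{-j}\epsilon_0$ with $j\ge0$, consider the simplices with $|Q|\le1$ and $\epsilon/2<|P\sd Q|\le\epsilon$. They satisfy $|P\setminus Q|>\epsilon/4$. For any small constant $c$, they have a Hausdorff $c\epsilon$-net of bounded cardinality. As in Step 2, the probability that one of them contains $\wh K$ is at most $Ce^{-n\epsilon/8}$. Sum over $\epsilon\ge t/n$, and use \eqref{eq:crude} for the simplices with $|P\sd Q|>\epsilon_0$. This gives $n\Delta_{d+1}\preceq1$.
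\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adapt}]
We may assume that $r\in\mathcal I$, since any other value can be replaced by $\infty$. As $|\wh P_r|\le1$, the definition \eqref{eq:pen} gives
\begin{equation}\label{eq:basic}
n\log|\wh P|+\tau\psi(\wh r)\le\tau\psi(r).
\end{equation}
Since $\psi\le CN$, the loss is bounded by a constant, so we may assume that $n$ is large. Then $|\wh P|\le1+2\tau\psi(r)/n\le2$.

Put $\xi=|P\setminus\wh P|$. We have $\xi\le\Delta_{r\vee\wh r}$; if $r=\wh r=d+1$, this holds because $|\wh P|\le1$. Since $\sum_{k\in\mathcal I}e^{-\psi(k)}\le C$, the bounds \eqref{eq:goal} and \eqref{eq:crude} show that, with probability at least $1-Ce^{-t}-Ce^{-cn}$,
\[
\xi\le1/2\qquad\text{and}\qquad n\Delta_k\le C_0\{\psi(k)+t\}\quad\text{for all }k\in\mathcal I,\ k\ge r.
\]
Here $C_0$ does not depend on $\tau$. On this event $\log|\wh P|\ge-2\xi$, so \eqref{eq:basic} gives $\psi(\wh r)\le\psi(r)+2n\xi/\tau$. Thus $n\xi\le C_0\{\psi(r)+2n\xi/\tau+t\}$, and the choice $\tau=4C_0$ yields $n\xi\preceq\psi(r)$. The theorem follows from $|\wh P\sd P|=2\xi+|\wh P|-1$.
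\end{proof}

\subsection{Proofs of lower bounds}

We use Fano's inequality in the following form.

\begin{proposition}\label{prop:fano}
Let $P_1,\dots,P_M\in\cC$ be subsets of a bounded measurable set $K$, with $\log M\ge3$. Suppose that $|K\setminus P_j|\le\epsilon|K|$ and $|P_i\sd P_j|\ge\gamma\epsilon|K|$ for all $i\ne j$, where $\epsilon\le\min\{1/2,\log M/(4n)\}$. Then $\risk(\cC)\ge\gamma\epsilon/8$.
\end{proposition}

\begin{proof}
The Kullback--Leibler divergence of $n$ uniform points on $P_j$ from $n$ uniform points on $K$ is $n\log(|K|/|P_j|)\le2n\epsilon\le\frac12\log M$. This bounds the mutual information between the sample and a uniformly chosen index $j$. By Fano's inequality, every estimator of $j$ errs with probability at least $\frac12-\frac13\log2>\frac14$. Apply this to the index of a $P_j$ nearest to $\wh P$. An error implies a loss of at least $\gamma\epsilon/2$.
\end{proof}

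We also use two forms of the Varshamov--Gilbert bound. Over an alphabet of size $q\ge16$ there are at least $q^{m/4}$ words of length $m$ at mutual Hamming distance at least $m/2$. This follows by greedy selection, since a ball of radius $m/2$ has at most $2^mq^{m/2}$ elements. For $m\ge8$ there are at least $2^{m/8}$ binary words at mutual distance at least $m/8$ \citep[Lemma 2.9]{Tsy}.

Let $s\ge1$, $H\ge12$ and $0<v\le1$. An \emph{$(s,H,v)$-pattern} for vertices consists of a polytope $Z\subset\R^{d-1}$ with at most $Cs$ faces in total, a set $U$, and at least $e^H$ polytopes $Q$ with at most $Cs$ vertices each, such that
\[
Z\times\{0\}\subset Q\subset U\subset Z\times[0,1],\qquad|U\setminus Q|\le Cv|Z|,\qquad|Q\sd Q'|\ge cv|Z|
\]
for all distinct members $Q,Q'$. A pattern for facets is defined in the same way, with facets of $Q$ counted instead of vertices. Taking products with a unit cube turns a pattern in one dimension into a pattern in every higher dimension.

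\begin{lemma}\label{lem:glue}
There is a constant $C_1\ge1$ with the following property. If an $(s,H,v)$-pattern exists and $C_1s\le r\le N$, then the corresponding class satisfies
\[
\risk(\cC_r)\gtrsim\frac rn\min\Big\{\frac Hs,\ \frac{vN}r\Big\}.
\]
\end{lemma}

\begin{proof}
We first change the base of the pattern to the cube $F=[-1,1]^{d-1}$. By John's theorem we may assume that $c_0F\subset Z\subset F/2$. Apply the projective map
\[
(x,h)\mapsto\Big(\frac x{1+h},\ \frac14+\frac{c_0h}{4(1+h)}\Big).
\]
On $Z\times[0,1]$ it preserves polytopes and their faces, and its Jacobian has order one. The image $Q^*$ of $Q$ contains $Z^*=Z\times\{1/4\}$ and lies in the pyramid over $Z^*$ with apex $p=(0,(1+c_0)/4)$. The infinite cone from $p$ through $Z^*$ also contains $F\times\{0\}$. A segment from $Q^*$ to $A=\conv((F\times\{0\})\cup Z^*)$ therefore passes through $Z^*$, so $A\cup Q^*$ is convex. It lies in the pyramid over $F$ with apex $(0,1)$, and hence
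\[
A\cup Q^*=\{(x,h):x\in F,\ 0\le h\le g_Q(x)\},\qquad g_Q\text{ concave},\quad0\le g_Q(x)\le1-\|x\|_\infty .
\]
A face of $A$ is determined by a face of $F$ and a face of $Z$. Thus $A\cup Q^*$ has at most $Cs$ vertices or facets, according to the type of the pattern.

Let $b=\lfloor(r/(C_1s))^{1/(d-1)}\rfloor$ and $m=b^{d-1}\asymp r/s$. Divide $[0,2b]^{d-1}$ into cubes $x^{(j)}+F$, $1\le j\le m$. Let $\phi$ interpolate $t(2b-t)/2$ linearly at the even integers, and put $f(x)=\sum_i\phi(x_i)$. For a word $(Q_1,\dots,Q_m)$ of members of the pattern and for $0<\kappa\le1$, define
\[
\Phi(x)=f(x)+\kappa\,g_{Q_j}(x-x^{(j)}),\qquad x\in x^{(j)}+F .
\]
The function $\Phi$ is continuous, and it is concave on each cube. Consider a line with direction $\theta$ that crosses the walls one at a time. At a wall normal to the $i$th axis, the derivative of $f$ along the line drops by $2|\theta_i|$. Both one-sided derivatives of the second term have absolute value at most $|\theta_i|$. So $\Phi$ is concave along such lines, and by continuity it is concave everywhere.

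Consequently $P=\{(x,h):x\in[0,2b]^{d-1},\ -b^2\le h\le\Phi(x)\}$ is a convex polytope. Over each cube, its upper boundary is an affine image of that of $A\cup Q_j^*$. It has at most $Cms$ vertices or facets, so $P\in\cC_r$ when $C_1$ is large enough.

Keep $M\ge e^{mH/4}$ words at mutual distance at least $m/2$, and let $K$ be the union of their polytopes. Then $|K|\asymp mb^2$, $|K\setminus P|\lesssim\kappa mv$ and $|P\sd P'|\gtrsim\kappa mv$. Proposition \ref{prop:fano} applies with $\gamma\asymp1$ and $\epsilon=C\kappa v/b^2$, as long as $\epsilon\le\min\{1/2,mH/(16n)\}$. The largest admissible $\kappa$ gives $\epsilon\gtrsim\min\{mH/n,v/b^2\}$. Finally, $m\le N$ implies $b^{-2}\ge N/n$.
\end{proof}

The point sets in part (iii) of the next lemma are $(0,k,2)$-nets in base $7$ \citep{Nie}. The use of rectangles of equal area and all aspect ratios to gain a logarithm in dimension four is inspired by \citet{PT} and \citet{CMK}.

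\begin{lemma}\label{lem:patterns}
Let $q\ge e^{12}$ be an integer, and let $s=7^k$ be sufficiently large. There exist
\begin{enumerate}
\item[(i)] for $d=2$, a $(1,\log q,2^{-q})$-pattern for both vertices and facets;
\item[(ii)] for $d=4$, an $(s,cs\log s,s^{-5})$-pattern for facets;
\item[(iii)] for $d=4$, an $(s,cs\log s,s^{-2}\log s)$-pattern for vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $U=[0,1]^2$ and remove from an upper corner a congruent copy of one of the triangles \eqref{eq:corner}, with $\kappa=1$.

For (ii) and (iii), identify $\R^4$ with $\mathbb C^2$ and let
\[
D=\conv\{e^{\ii\pi j/(2s)}:0\le j\le2s\},\qquad U=D\times D .
\]
The height of $(z,w)$ is $\operatorname{Im}z$. The base is the prism $Z=[-1,1]\times D$, which has $O(s)$ faces.

The polytope $U$ is simple and has $4s+2$ facets. Choose $s^2$ of its vertices with both coordinates different from $\pm1$. Each spans a simplex with the four points one third of the way along its edges. These simplices are disjoint caps of $U$, miss the base, and have a common volume of order $s^{-6}$. Split them into $s$ groups of size $s$ and remove one from each group, which adds $s$ facets. There are at least $s^{s/4}$ such choices, any two of which differ in at least $s/2$ groups. This proves (ii).

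We prove (iii) in three steps.

\textbf{Step 1: the polytopes.}
Write points $(a,b)\in[0,1)^2$ with base $7$ digits $a_1,a_2,\dots$ and $b_1,b_2,\dots$. For $1\le j\le k$, a \emph{block} of type $j$ is the rectangle obtained by fixing $a_1,\dots,a_{k-j}$ and $b_1,\dots,b_{j-1}$. It has area $7/s$, and the digits $(a_{k-j+1},b_j)$ divide it into $7\times7$ cells. Assign to every block $R$ a permutation $\sigma_R$ of $\{0,\dots,6\}$, either the identity or the shift by $3$ modulo $7$. Let $Y$ consist of those centers of the squares of the $s\times s$ grid that satisfy
\begin{equation}\label{eq:net}
b_j=\sigma_{R_j}(a_{k-j+1}),\qquad j=1,\dots,k,
\end{equation}
where $R_j$ is the block of type $j$ containing the point. Given $a$, these equations determine $b_1,\dots,b_k$ in turn, so $\#Y=s$. Given a block $R$ of type $j$ and a value of $a_{k-j+1}$, equations $j-1,\dots,1$ determine $a_{k-j+2},\dots,a_k$ in turn. Hence $R$ contains exactly seven points of $Y$, one in each cell $(i,\sigma_R(i))$. If $\sigma_R$ is the identity, the central cell contains a point of $Y$. If it is the shift, the central $3\times3$ cells contain none.

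Put $y(a,b)=(e^{\ii\pi a},e^{\ii\pi b})$ and
\[
Q_Y=\conv\big(y(Y)\cup(\{\pm1\}\times D)\cup(D\times\{\pm1\})\big).
\]
This polytope lies in $U$ and contains the base. It has $O(s)$ vertices, all of the form $y(a,b)$ with $(a,b)\in Y\cup\partial[0,1]^2$.

\textbf{Step 2: the missing volume.}
Let $L=2744$. We claim that every $Q_Y$ contains
\[
U_0=\{(z,w)\in U:(1-|z|)(1-|w|)\ge L^2/s^2\}.
\]
An interval of length $\alpha$ in $[0,1]$ contains a $7$-adic interval of length at least $\alpha/14$. So every axis-parallel rectangle in $[0,1]^2$ of area at least $14^2\cdot7/s=L/(2s)$ contains a block, and hence a point of $Y$.

Fix $(z,w)\in U_0$ and real linear functionals $f,g$ on $\mathbb C$. It suffices to find $(z',w')\in Q_Y$ with $f(z')+g(w')\ge f(z)+g(w)$. If $f(z')\ge f(z)$ for some $z'\in\{\pm1\}$, we use $(z',w)$, and we argue symmetrically for $g$. Otherwise the arc $\{z':|z'|=1,\ f(z')\ge f(z)\}$ misses $\pm1$. It contains a vertex of $D$, so it lies in the upper half circle. Its length is at least $2\arccos|z|\ge\sqrt{8(1-|z|)}$. The same holds for $g$ and $w$. The product of the two arcs is the image under $y$ of a rectangle of area at least $8L/(\pi^2s)>L/(2s)$. It therefore contains a point of $y(Y)$, which proves the claim. Integration in polar coordinates now gives
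\begin{equation}\label{eq:missing}
|U\setminus Q_Y|\le|U\setminus U_0|\lesssim s^{-2}\log s .
\end{equation}

\textbf{Step 3: separation.}
Call a block \emph{small} if both sides have length at most $7^{-3}$. There are $(k-6)s/7\asymp s\log s$ small blocks. Let $R=I\times J$ be one of them, with center $(a_R,b_R)$ and side lengths $\alpha,\beta$. Suppose that $\sigma_R$ is the identity for $Y$ and the shift for $Y'$. Consider the affine function
\[
\ell_R(z,w)=\frac{49}{\alpha^2}\big\{1-\operatorname{Re}(ze^{-\ii\pi a_R})\big\}+\frac{49}{\beta^2}\big\{1-\operatorname{Re}(we^{-\ii\pi b_R})\big\}.
\]
Both summands are nonnegative on $U$. We have $2t^2\le1-\cos\pi t\le5t^2$ for $|t|\le1$. By Step 1, some $y_R\in y(Y)$ therefore satisfies $\ell_R(y_R)\le5/2$, whereas $\ell_R\ge9/2$ at every vertex of $Q_{Y'}$.

Let $W_I=\{\varrho e^{\ii\pi a}:a\in I,\ L\alpha^2\le1-\varrho\le2L\alpha^2\}$, and define $W_J$ in the same way with $\beta$. Since $2L\alpha^2<1/2$, we have $|W_I|\asymp\alpha^3$. Since $D$ contains the upper half disc of radius $1-s^{-2}$, we have $W_I\subset D$. The relation $\alpha\beta=7/s$ then shows that $W_I\times W_J$ lies in $U_0$ and has volume of order $s^{-3}$. On this set $\ell_R\le1/\lambda$ for an absolute constant $\lambda\in(0,1)$. Put
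\[
E_R=(1-\lambda)y_R+\lambda(W_I\times W_J).
\]
By convexity $E_R\subset Q_Y$, and $\ell_R\le7/2$ on $E_R$. Thus $E_R\subset Q_Y\setminus Q_{Y'}$ and $|E_R|\asymp s^{-3}$.

The sets $E_R$ have bounded overlap. Indeed, a point $(z,w)\in E_R$ satisfies $|z|\le1-\lambda L\alpha^2$ and $\operatorname{Re}(ze^{-\ii\pi a_R})\ge1-\alpha^2$, and likewise for $w$. These inequalities give
\[
\lambda L\alpha^2\le1-|z|\le\alpha^2,\qquad|\pi^{-1}\arg z-a_R|\le\alpha,\qquad|\pi^{-1}\arg w-b_R|\le\beta .
\]
For a given point, the first relation leaves boundedly many types of block, and the other two leave at most nine blocks of each type. Consequently, if two assignments differ on $l$ small blocks, then $|Q_Y\sd Q_{Y'}|\gtrsim ls^{-3}$. The binary Varshamov--Gilbert bound provides at least $e^{cs\log s}$ assignments with $l\gtrsim s\log s$ for every pair. Together with \eqref{eq:missing}, this proves (iii).
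\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For $r=d+1$, take simplices $P'\subset P$ with $|P'|=(1-\frac1{2n})|P|$. The laws of the two samples have total variation distance at most $1/2$, so the two-point method gives $\risk(\cC_{d+1})\gtrsim1/n$.

Let $d+2\le r\le N$. If $r\ge C_1$, apply Lemma \ref{lem:glue} to pattern (i) with $q=\lceil e^{12}\rceil+\lfloor\frac12\log_2(N/r)\rfloor$. Since $2^{-q}N/r\gtrsim\sqrt{N/r}\gtrsim\log q$, we obtain
\[
\risk(\cC_r)\gtrsim\frac rn\log\log(16N/r).
\]
If $r<C_1$, the same bound follows from \eqref{eq:d+2}.

Suppose in addition that $d\ge4$, and put $x=\min\{r,N/r\}$. If $x$ is bounded by a constant, the last display already gives the result. Otherwise let $s$ be the largest power of $7$ not exceeding $x^{1/6}$. Then $s$ is large and $C_1s\le r$. Patterns (ii) and (iii) both have $v\ge s^{-5}$, so that $vN/r\ge s$. Lemma \ref{lem:glue} gives $\risk(\cC_r)\gtrsim(r/n)\log s\asymp(r/n)\log x$.

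Finally, let $r\ge d+2$ and $r>N$. If $N\ge d+2$, use $\cC_{\lfloor N\rfloor}\subset\cC_r$. If $N<d+2$, use \eqref{eq:d+2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vc}]
The upper bound is that of \citet{Kup}. For the lower bound we may assume that $r$ is large. Take pattern (iii), multiplied by $[0,1]^{d-4}$, with $s\asymp r$ chosen so that its members lie in $\cV_r$. These $e^{cs\log s}$ polytopes are $c$-separated in $L_1(\mu)$, where $\mu$ is the uniform distribution on $(U\setminus U_0)\times[0,1]^{d-4}$. By \citet{Hau}, a $c$-separated family in a class of VC dimension $V$ has at most $e(V+1)(2e/c)^V$ members. Hence $V\gtrsim s\log s$.
\end{proof}

\appendix
\section{Proofs of auxiliary results}

Lemmas \ref{lem:count} and \ref{lem:entropy} both rest on the following estimate. It is a form of the known bounds on volume growth in Hilbert geometry and on packings of Macbeath regions \citep{Tho,AFM,VW}. We include a short proof by the logarithmic Laplace transform, a tool used for convex bodies by \citet{Kla} and \citet{BE}. Write $K_\delta=\{x:x+\delta\B\subset K\}$.

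\begin{lemma}\label{lem:growth}
If $K\subset R\B$ is a convex body and $\delta>0$, then $\int_{K_\delta}u(x)^{-1}dx\le C(R/\delta)^{(d-1)/2}$.
\end{lemma}

\begin{proof}
By scaling, take $R=1$. For $y\in\R^d$, let $X$ have density proportional to $e^{\langle y,\cdot\rangle}$ on $K$, with mean $x(y)$ and covariance $\Gamma(y)$. The map $y\mapsto x(y)$ is a diffeomorphism of $\R^d$ onto the interior of $K$, with derivative $\Gamma(y)$ \citep[Theorem 3.6]{Bro}.

For a unit vector $\theta$, the variable $h_K(\theta)-\langle\theta,X\rangle$ is nonnegative and has a log-concave density. Its standard deviation is therefore at most its mean \citep{KPB}. This says that $x(y)+\Gamma(y)^{1/2}\B\subset K$, whence $u(x(y))^2\gtrsim\det\Gamma(y)$.

Next, fix $y$ and let $x_0$ maximize $\langle y,\cdot\rangle$ on $K$. The function
\[
\lambda\mapsto\lambda^d\int_Ke^{\lambda\langle y,x-x_0\rangle}dx=\int_{\lambda(K-x_0)}e^{\langle y,x\rangle}dx
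\]
is nondecreasing. Its logarithmic derivative at $\lambda=1$ gives $h_K(y)-\langle y,x(y)\rangle\le d$. Thus $x(y)\in K_\delta$ implies $\|y\|\le d/\delta$, and
\[
\int_{K_\delta}\frac{dx}{u(x)^2}\le\int_{\|y\|\le d/\delta}\frac{\det\Gamma(y)}{u(x(y))^2}\,dy\lesssim\delta^{-d}.
\]
The shell $K_\delta\setminus K_{2\delta}$ has volume $O(\delta)$. By the Cauchy--Schwarz inequality, the integral of $1/u$ over it is $O(\delta^{-(d-1)/2})$. Apply this with $2^j\delta$ in place of $\delta$ and sum over $j\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
The quantity $m_P$ is invariant under volume-preserving affine maps, so assume that $c\B\subset P\subset C\B$. For $0<\delta<1$ we have $(1-\delta)P\subset P_{c\delta}$. By Lemma \ref{lem:growth}, this set contributes $O(\delta^{-(d-1)/2})$ to $m_P$. The shell $P\setminus(1-\delta)P$ has volume at most $d\delta$ and contributes at most $dn\delta$. The choice $\delta=n^{-2/(d+1)}$ gives $m_P\lesssim N$.

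For the second bound take $\delta=T^{-2/(d-1)}$, so that $(1-\delta)P$ contributes $O(T)$. The barycentric subdivision of $\partial P$ has at most $T$ simplices of dimension $d-1$. Their cones from the origin cut the shell into frusta, each of which is a union of $d$ simplices. The shell is thus covered by at most $dT$ simplices $\Sigma\subset P$ of total volume at most $d\delta$.

Let $\lambda_0,\dots,\lambda_d$ be the barycentric coordinates of $x\in\Sigma$, and consider the region where $\lambda_0$ is the largest. Changing each $\lambda_i$, $i\ge1$, by at most $\lambda_i/d$ keeps the point in $\Sigma$. Hence $u(x)\gtrsim|\Sigma|\lambda_1\cdots\lambda_d$. With $\eta=\min\{1,(n|\Sigma|)^{-1}\}$, summing over the $d+1$ such regions gives
\[
\int_\Sigma\frac{dx}{u(x)\vee n^{-1}}\lesssim\int_{[0,1]^d}\frac{d\lambda}{(\lambda_1\cdots\lambda_d)\vee\eta}\le\Big(\int_0^1\frac{dt}{t\vee\eta}\Big)^d\lesssim\log^d(e^d+n|\Sigma|).
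\]
The function $t\mapsto\log^d(e^d+t)$ is positive, increasing and concave on $[0,\infty)$. By Jensen's inequality, the shell contributes at most $CT\log^d(e^d+n\delta/T)$. The lemma follows because $n\delta/T=(N/T)^{(d+1)/(d-1)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
By \citet{Bron}, for $0<\delta\le1$ the nonempty compact convex subsets of $\B$ have a Hausdorff $\delta$-net of at most $\exp(C\delta^{-(d-1)/2})$ such sets. This proves the lemma when $k\ge\epsilon^{-(d-1)/2}$.

Otherwise put $\delta=k^{-2/(d-1)}>\epsilon$ and $\eta=\epsilon/(6\delta)$. Adding $2\delta\B$ to the members of the $\delta$-net gives at most $e^{Ck}$ convex bodies $K\subset3\B$. For every $Q=\conv\{v_1,\dots,v_k\}\subset\B$, one of them satisfies
\[
Q+\delta\B\subset K\subset Q+3\delta\B .
\]
For each $K$, fix a maximal $\eta$-separated subset $G_K$ of $K_\delta$ in the Thompson metric of $K$. The balls $B(g,\eta/2)$, $g\in G_K$, are disjoint and lie in $K_{\delta/2}$. By \eqref{eq:balls}, the integral of $1/u$ over each of them is at least $c\eta^d$. Lemma \ref{lem:growth} therefore gives $\#G_K\le Ck\eta^{-d}$.

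Each $v_i$ lies in $K_\delta$, so there is $g_i\in G_K$ with $\rho(v_i,g_i)<\eta$. Let $Q'=\conv\{g_1,\dots,g_k\}$. For a unit vector $\theta$, put $\ell(x)=h_K(\theta)-\langle\theta,x\rangle$. Then
\[
h_K(\theta)-h_Q(\theta)=\min_i\ell(v_i)\le3\delta,\qquad h_K(\theta)-h_{Q'}(\theta)=\min_i\ell(g_i).
\]
The two minima agree up to a factor $e^\eta$. Hence $|h_Q(\theta)-h_{Q'}(\theta)|\le3\delta(e^\eta-1)\le\epsilon$, so $Q'$ is within Hausdorff distance $\epsilon$ of $Q$. The set $G_K$ has at most $(C\eta^{-d})^k$ subsets of size at most $k$. The logarithm of the number of possible sets $Q'$ is thus at most $Ck\log(e\delta/\epsilon)$. Since $(\delta/\epsilon)^{(d-1)/2}=\epsilon^{-(d-1)/2}/k\ge1$, this is the stated bound.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem[Abdelkader and Mount(2026)]{AM} Abdelkader, A. and Mount, D.~M. (2026). Convex approximation and the Hilbert geometry. arXiv:2607.28885.
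\bibitem[Aggarwal et~al.(1985)]{ACY} Aggarwal, A., Chang, J.~S. and Yap, C.~K. (1985). Minimum area circumscribing polygons. \emph{Visual Comput.} 1, 112--117.
\bibitem[Arya et~al.(2017)]{AFM} Arya, S., da Fonseca, G.~D. and Mount, D.~M. (2017). On the combinatorial complexity of approximating polytopes. \emph{Discrete Comput. Geom.} 58, 849--870.
\bibitem[B\'ar\'any and Buchta(1993)]{BB} B\'ar\'any, I. and Buchta, C. (1993). Random polytopes in a convex polytope, independence of shape, and concentration of vertices. \emph{Math. Ann.} 297, 467--497.
\bibitem[B\'ar\'any and Larman(1988)]{BL} B\'ar\'any, I. and Larman, D.~G. (1988). Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} 35, 274--291.
\bibitem[Blumer et~al.(1989)]{BEHW} Blumer, A., Ehrenfeucht, A., Haussler, D. and Warmuth, M.~K. (1989). Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM} 36, 929--965.
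\bibitem[Bronshtein(1976)]{Bron} Bronshtein, E.~M. (1976). $\epsilon$-entropy of convex sets and functions. \emph{Siberian Math. J.} 17, 393--398.
\bibitem[Brown(1986)]{Bro} Brown, L.~D. (1986). \emph{Fundamentals of Statistical Exponential Families}. IMS.
\bibitem[Brunel(2013)]{B13} Brunel, V.-E. (2013). Adaptive estimation of convex polytopes and convex sets from noisy data. \emph{Electron. J. Stat.} 7, 1301--1327.
\bibitem[Brunel(2016)]{B16} Brunel, V.-E. (2016). Adaptive estimation of convex and polytopal density support. \emph{Probab. Theory Related Fields} 164, 1--16. arXiv:1309.6602.
\bibitem[Brunel(2017)]{B17} Brunel, V.-E. (2017). Uniform deviation and moment inequalities for random polytopes with general densities in arbitrary convex bodies. arXiv:1704.01620.
\bibitem[Brunel(2018)]{B18} Brunel, V.-E. (2018). Methods for estimation of convex sets. \emph{Statist. Sci.} 33, 615--632. arXiv:1709.03137.
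\bibitem[Bubeck and Eldan(2015)]{BE} Bubeck, S. and Eldan, R. (2015). The entropic barrier: a simple and optimal universal self-concordant barrier. \emph{Conference on Learning Theory}.
\bibitem[Csik\'os et~al.(2019)]{CMK} Csik\'os, M., Mustafa, N.~H. and Kupavskii, A. (2019). Tight lower bounds on the VC-dimension of geometric set systems. \emph{J. Mach. Learn. Res.} 20(81), 1--8.
\bibitem[Ewald et~al.(1970)]{ELR} Ewald, G., Larman, D.~G. and Rogers, C.~A. (1970). The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space. \emph{Mathematika} 17, 1--20.
\bibitem[Gao et~al.(2020)]{GHZ} Gao, C., Han, F. and Zhang, C.-H. (2020). On estimation of isotonic piecewise constant signals. \emph{Ann. Statist.} 48, 629--654. arXiv:1705.06386.
\bibitem[Haussler(1995)]{Hau} Haussler, D. (1995). Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A} 69, 217--232.
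\bibitem[Karlin et~al.(1961)]{KPB} Karlin, S., Proschan, F. and Barlow, R.~E. (1961). Moment inequalities of P\'olya frequency functions. \emph{Pacific J. Math.} 11, 1023--1033.
\bibitem[Klartag(2006)]{Kla} Klartag, B. (2006). On convex perturbations with a bounded isotropic constant. \emph{Geom. Funct. Anal.} 16, 1274--1290.
\bibitem[Kupavskii(2020)]{Kup} Kupavskii, A. (2020). The VC-dimension of $k$-vertex $d$-polytopes. \emph{Combinatorica} 40, 869--874. arXiv:2004.04841.
\bibitem[Niederreiter(1992)]{Nie} Niederreiter, H. (1992). \emph{Random Number Generation and Quasi-Monte Carlo Methods}. SIAM.
\bibitem[Pach and Tardos(2013)]{PT} Pach, J. and Tardos, G. (2013). Tight lower bounds for the size of epsilon-nets. \emph{J. Amer. Math. Soc.} 26, 645--658.
\bibitem[Shen et~al.(2022)]{SHH} Shen, Y., Han, Q. and Han, F. (2022). On a phase transition in general order spline regression. \emph{IEEE Trans. Inform. Theory} 68. arXiv:2004.10922.
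\bibitem[Shephard and Webster(1965)]{SW} Shephard, G.~C. and Webster, R.~J. (1965). Metrics for sets of convex bodies. \emph{Mathematika} 12, 73--88.
\bibitem[Tholozan(2017)]{Tho} Tholozan, N. (2017). Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\R)$. \emph{Duke Math. J.} 166, 1377--1403.
\bibitem[Tsybakov(2009)]{Tsy} Tsybakov, A.~B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.
\bibitem[Vernicos and Walsh(2021)]{VW} Vernicos, C. and Walsh, C. (2021). Flag-approximability of convex bodies and volume growth of Hilbert geometries. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54. arXiv:1809.09471.
\end{thebibliography}

\end{document}
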